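# The dimension of almost isometric embeddings of $\ell_p^n$ into $\ell_r^m$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<r<p\le 2$, the space $\ell_p^n$ embeds with distortion $1+\varepsilon$ into $\ell_r^m$ with $m$ proportional to $n$. We show that, for large $n$, the best constant of proportionality has order exactly $\varepsilon^{-2}$. This determines the dependence on $\varepsilon$ in the theorems of Figiel–Lindenstrauss–Milman and Johnson–Schechtman. We give applications to zonotopes and to finitely supported spectral measures of stable distributions.

## 1. Main result and remarks

The space $\ell_1^m$ has almost Euclidean subspaces of dimension proportional to $m$ (see [FLM]). Johnson and Schechtman [JS1] proved that it also contains almost isometric copies of $\ell_p^n$ of proportional dimension when $1<p<2$. The known constructions are random, and one may ask whether a better choice of subspace could lose less dimension as the distortion approaches one. Theorem 1.1 answers this question up to constant factors. The facts we use and the earlier results are collected in Section 2.

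Let $0<r<p\le2$ and $0<\varepsilon\le1$. Write $N_{p,r}(n,\varepsilon)$ for the smallest $m$ for which some real $m\times n$ matrix $A$ satisfies
$$\|x\|_p\le\|Ax\|_r\le(1+\varepsilon)\|x\|_p,\qquad x\in\mathbb R^n.\tag{1}$$

**Theorem 1.1.** *Let $p$, $r$ and $\varepsilon$ be as above.*

*(i) If $p<2$ and $n\ge\varepsilon^{-3}$, then $N_{p,r}(n,\varepsilon)\ge c(p,r)\,n/\varepsilon^2$.*

*(ii) If $a>0$ and $n\ge\varepsilon^{-a}$, then $N_{2,r}(n,\varepsilon)\ge c(r,a)\,n/\varepsilon^2$.*

*(iii) For every $n$, we have $N_{p,r}(n,\varepsilon)\le C(p,r)\,n/\varepsilon^2$.*

*The constants are positive and finite. In particular, for all $0<r<p\le2$,*
$$N_{p,r}(n,\varepsilon)\asymp\frac n{\varepsilon^2}\qquad\text{whenever }n\ge\varepsilon^{-3}.$$

**Remark 1.2.** The lower bounds (i) and (ii) are the main new statements. They hold for every matrix $A$. Part (iii) is known for $r=1$ [T1] and for $p=2$, $r\ge1$ [G]. We prove it in all cases by the established entropy method.

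**Remark 1.3.** Some condition relating $n$ and $\varepsilon$ is necessary; see Example 4.1. We do not claim that the exponent $3$ in (i) is optimal.

## 2. Background

### 2.1. Gaussian and stable vectors

We write $|x|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_{HS}$ for the operator and Hilbert–Schmidt norms. We put
$$[x]=\Big(\frac1n\sum_i|x_i|^p\Big)^{1/p}.$$
The letters $g$ and $G$ denote a standard Gaussian variable and a standard Gaussian vector, and $\gamma_q=\mathbb E|g|^q$. Positive constants $c,C$ may change from line to line and depend only on $p$, $r$ and $a$.

We need the following standard facts; see [LT] and [ST].

**(F1) Gaussian interpolation.** Let $\Sigma$ be a covariance matrix with unit diagonal, and let $Z^s$ be centered Gaussian with covariance $(1-s)I+s\Sigma$. If $\Psi$ is smooth and bounded, with bounded derivatives, then
$$\mathbb E\Psi(Z^1)-\mathbb E\Psi(Z^0)=\int_0^1\sum_{i<k}\Sigma_{ik}\,\mathbb E\,\partial_i\partial_k\Psi(Z^s)\,ds.$$
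In particular, $\operatorname{Cov}(f(Z^1_i),f(Z^1_k))\le|\Sigma_{ik}|$ for such a function $f$ on $\mathbb R$ with $|f'|\le1$.

**(F2) Gaussian polynomials.** If $B$ is symmetric with trace zero and $K$ is even, then $\mathbb E\langle BG,G\rangle^K\le C_K\|B\|_{HS}^K$. If $J$ is a smooth, bounded, vector-valued function with bounded derivatives, then Bessel's inequality for its Hermite expansion gives
$$\|\mathbb E\nabla^KJ(G)\|_{HS}^2\le K!\,\mathbb E|J(G)|^2.$$

**(F3) Stable laws.** Let $S=(S_1,\dots,S_n)$ have independent coordinates with characteristic function $e^{-|t|^p}$. Then $\langle S,x\rangle$ is distributed as $\|x\|_pS_1$, and $\mathbb E|S_1|^r<\infty$. For $0<r<2$ there is $c_r>0$ such that $|t|^r=c_r\int_0^\infty(1-\cos\lambda t)\lambda^{-1-r}d\lambda$. Hence
$$h(t,v):=\mathbb E|t+\sqrt v\,g|^r=c_r\int_0^\infty\big(1-e^{-v\lambda^2/2}\cos\lambda t\big)\lambda^{-1-r}\,d\lambda.\tag{2}$$

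**(F4) Symmetrization and Dudley's bound.** Let $U_1,\dots,U_m$ be i.i.d., and let $(f_x)$ be a uniformly bounded, separable family of functions containing $0$. Let $\mathcal N(t)$ be its covering number at radius $t$ for the pseudometric
$$\rho(x,y)=\Big(\frac1m\sum_j\big(f_x(U_j)-f_y(U_j)\big)^2\Big)^{1/2}.$$
Then
$$\mathbb E\sup_x\Big|\frac1m\sum_jf_x(U_j)-\mathbb Ef_x(U_1)\Big|\le\frac C{\sqrt m}\,\mathbb E\int_0^\infty\sqrt{\log\mathcal N(t)}\,dt.$$

**(F5) The dual Sudakov inequality** [PT]. For any seminorm $\|\cdot\|_*$ on $\mathbb R^n$, a Euclidean ball of radius $R$ can be covered by at most $\exp\big(C(R\,\mathbb E\|G\|_*/t)^2\big)$ balls of $\|\cdot\|_*$-radius $t$.

### 2.2. Related work

For $p=2$ and $r\ge1$, the argument of [FLM] gives $m\le Cn\varepsilon^{-2}\log(2/\varepsilon)$, and Gordon [G] removed the logarithm. For $p<2$, embeddings with $m\le C(\varepsilon)n$ were found in [JS1] when $r\le1$. Pisier [P] gave a more general construction based on series representations of stable vectors. See [BLM] and the survey [JS2] for the remaining values of $r$. Talagrand [T1] proved that an $n$-dimensional subspace of $L_1$ with bounded $K$-convexity constant embeds with $m\le Cn/\varepsilon^2$. Our proof of (iii) follows the scheme of [BLM] and [T2].

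In the other direction, Bourgain, Lindenstrauss and Milman [BLM] proved that
$$N_{2,1}(n,\varepsilon)\ge c_n\varepsilon^{-2(n-1)/(n+2)},$$
and Matoušek [M] obtained a matching upper bound for fixed $n\ge5$. These results concern fixed dimension and do not give the order of $N_{2,1}(n,\varepsilon)/n$ as $n\to\infty$. Lower bounds with quadratic dependence on $1/\varepsilon$ are also known for cut sparsifiers [ACK] and, up to logarithms, for subspace embeddings [LWW]. There the graph or subspace is chosen to be hard to approximate, whereas in (1) the space is prescribed. We know of no earlier lower bound of order $n/\varepsilon^2$ for any of the pairs $(p,r)$ considered here.

## 3. Proof of Theorem 1.1

We first prove the lower bound for $p<2$, where the argument is simpler. We then treat $p=2$, and finally prove the upper bound.

Both lower bounds start from the same normalization. Suppose that (1) holds, and delete the zero rows of $A$. Since $m\ge n$, we may assume that $\varepsilon$ is below a small constant. Then $n$ is above a large constant.

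Let $a_1,\dots,a_m$ be the rows, and put
$$u_j=\frac{a_j}{|a_j|},\qquad w_j=\frac{|a_j|^r}{\sum_l|a_l|^r},\qquad F(x)=\sum_jw_j|\langle u_j,x\rangle|^r.$$
We call $w_j$ the weight of row $j$. For some $\kappa>0$,
$$\kappa[x]^r\le F(x)\le(1+3\varepsilon)\kappa[x]^r,\qquad x\in\mathbb R^n.\tag{3}$$

*Proof of Theorem 1.1(i).* For $0<\theta<1$ and $y\ge0$, Taylor's formula gives
$$0\le1+\theta(y-1)-y^\theta=\theta(1-\theta)(y-1)^2\int_0^1(1-s)(1-s+sy)^{\theta-2}ds\le(y-1)^2.$$
Let $X$ be a random vector such that $Y=[X]^p$ has mean $\mu>0$. Taking $\theta=r/p$ and $y=Y/\mu$, we get from (3) that
$$\kappa\mu^{r/p}\Big(1-\frac{\operatorname{Var}Y}{\mu^2}\Big)\le\mathbb EF(X)\le\kappa\mu^{r/p}(1+3\varepsilon).\tag{4}$$
For $X=G$ we have $\mu=\gamma_p$, $\operatorname{Var}Y\le C/n\le C\varepsilon$ and $\mathbb EF(X)=\gamma_r$. Therefore $\kappa\gamma_p^{r/p}/\gamma_r=1+O(\varepsilon)$.

Put $v_{ji}=u_{ji}^2$, so that $\sum_iv_{ji}=1$, and define
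$$\Phi(t)=\sum_jw_j\Big(\sum_iv_{ji}t_i\Big)^{r/2},\qquad t\in[0,2]^n.$$
Let $T$ be a random vector in $[0,2]^n$ independent of $G$. Write $\bar T=\frac1n\sum_iT_i^{p/2}$, and suppose that $\mathbb E\bar T>0$. For $X_i=\sqrt{T_i}\,G_i$ we have
$$\mathbb EF(X)=\gamma_r\mathbb E\Phi(T),\qquad \mu=\gamma_p\mathbb E\bar T,\qquad \operatorname{Var}Y\le\gamma_p^2\operatorname{Var}\bar T+C/n.$$
Thus (4) yields
$$1-C\,\frac{\varepsilon+\operatorname{Var}\bar T}{(\mathbb E\bar T)^2}\le\frac{\mathbb E\Phi(T)}{(\mathbb E\bar T)^{r/p}}\le1+C\varepsilon\le2.\tag{5}$$
The remaining argument applies (5) to several choices of $T$.

**Step 1.** We show that rows with two large entries carry a fixed proportion of the weight.

Let $i(j)\ne k(j)$ be the positions of the largest and second largest of the numbers $v_{ji}$. Put $b_j=1-v_{j,i(j)}$, and define $\beta>0$ by $4\beta=2^{-r/p}-\frac12$.

First let the $T_i$ be independent Bernoulli variables with mean $\frac12$. Since
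$$\Big(\sum_iv_{ji}T_i\Big)^{r/2}\le T_{i(j)}+b_j^{r/2},$$
the lower bound in (5) gives $\sum_jw_jb_j^{r/2}\ge3\beta$ for small $\varepsilon$. The rows with $b_j^{r/2}\ge\beta$ therefore have total weight at least $2\beta$.

Since $p<2$, we can define constants $\delta,\eta\in(0,1)$ by
$$8\delta^{r/p-r/2}=\beta^2,\qquad\eta=\delta\beta^{2/r}/8.$$
Now let the $T_i$ be independent Bernoulli variables with mean $\delta$. Consider a row with $b_j^{r/2}\ge\beta$ and $v_{j,k(j)}<\eta$. The sum $\sum_{i\ne i(j)}v_{ji}T_i$ has mean $\delta b_j$ and variance at most $\delta\eta b_j$. By Chebyshev's inequality, it is at least $\delta b_j/2$ with probability at least $\frac12$. This row thus contributes at least $w_j\beta\delta^{r/2}/4$ to $\mathbb E\Phi(T)$. By (5) we have $\mathbb E\Phi(T)\le2\delta^{r/p}$, so all such rows together have weight at most $\beta$.

Call row $j$ *good* if $v_{j,k(j)}\ge\eta$. We have shown that the good rows have total weight at least $\beta$.

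**Step 2.** We obtain a graph of bounded degree from the good rows.

Choose a constant $L\ge1$ with $2(2/L)^{r/p}\le\beta\eta^{r/2}/2$, and put $D=Lm/n\ge1$. Regard each good row as an edge $\{i(j),k(j)\}$ of a multigraph on $\{1,\dots,n\}$. The set $E$ of vertices with degree greater than $D$ has at most $2n/L$ elements. By (5),
$$\Phi(\mathbf 1_E)\le2(2/L)^{r/p}\le\beta\eta^{r/2}/2.$$
A good row whose edge meets $E$ contributes at least $w_j\eta^{r/2}$ to the left side. These rows therefore have total weight at most $\beta/2$.

Delete their edges, and merge parallel edges. The resulting graph $H$ has maximal degree at most $D$, and its edges come from good rows of total weight at least $\beta/2$.

**Step 3.** We correlate the coordinates of $T$ along $H$ without changing their individual laws.

Let $g_i,g_i'$ be independent standard Gaussians. With degrees and adjacency taken in $H$, put
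$$Z_i=\frac1{\sqrt2}\Big(g_i+\frac1{\sqrt D}\sum_{k\sim i}g_k+\sqrt{1-\frac{\deg i}D}\;g_i'\Big).$$
The covariance matrix $\Sigma$ of $Z$ has unit diagonal and nonnegative entries. Moreover,
$$\Sigma_{ik}\ge D^{-1/2}\ \text{ if }i\sim k,\qquad\sum_{i,k}\Sigma_{ik}\le\frac n2\big((1+\sqrt D)^2+1\big)\le3nD.$$

Let $\tau(z)=1+\mathbb P(g\le z)$, let $Z^s$ be as in (F1), and put $T^s_i=\tau(Z^s_i)$. The variables $\bar T^0$ and $\bar T^1$ have the same mean, which lies in $[1,2]$. By (F1), both have variance at most $3D/n$. Hence (5) gives
$$\mathbb E\Phi(T^0)-\mathbb E\Phi(T^1)\le C(\varepsilon+D/n).\tag{6}$$

Let $\Psi(z)=\Phi(\tau(z_1),\dots,\tau(z_n))$. For $i\ne k$,
$$-\partial_i\partial_k\Psi(z)=\frac r2\Big(1-\frac r2\Big)\tau'(z_i)\tau'(z_k)\sum_jw_jv_{ji}v_{jk}\Big(\sum_lv_{jl}\tau(z_l)\Big)^{r/2-2}.$$
The last factor is at least $\frac14$. With probability at least $\frac12$, both $|Z_i^s|$ and $|Z_k^s|$ are at most $2$, so $\mathbb E\tau'(Z_i^s)\tau'(Z_k^s)\ge c$. By (F1) and Step 2,
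$$\mathbb E\Phi(T^0)-\mathbb E\Phi(T^1)\ge c\sum_jw_j\sum_{i<k}\Sigma_{ik}v_{ji}v_{jk}\ge\frac{c\beta\eta^2}{2\sqrt D}.$$

Comparing with (6), we get $D^{-1/2}\le C(\varepsilon+D/n)$. If $D\le\varepsilon^{-2}$, then $D/n\le\varepsilon$, and it follows that $D\ge c\varepsilon^{-2}$. So in all cases $m=nD/L\ge cn/\varepsilon^2$. ∎

**Remark 3.1.** Step 3 is an analogue of Alon's theorem [A] that a graph of degree $D$ has a bisection smaller than average by a proportion of order $D^{-1/2}$. Vectors of the same form as $Z_i$ are used for maximum cuts in [CKL].

When $p=2$, Step 1 fails, since all entries of a row may be small. We instead smooth $F$ and add Gaussian noise along eigenvectors of the Hessian of the smoothed function. The use of Hessian eigendirections to find large values appears in Subag's work on spin glasses [S]. The last step of the proof is a positivity argument of the kind used for the Welch bounds [W] and in [BLM].

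The following lemma controls the error in linearizing with respect to the variance of the noise. Its main point is that this error is largest at the origin.

**Lemma 3.2.** *Let $K\ge2$ be even, let $h$ be as in (2), and put*
$$\xi(t)=\frac{c_r}2\int_0^\infty e^{-K\lambda^2/2}\cos(\lambda t)\,\lambda^{1-r}\,d\lambda.$$
*There are numbers $\alpha_1,\dots,\alpha_{K-1}$, depending only on $K$, such that for $t\in\mathbb R$ and $s\ge-1$,*
$$\sum_{l=1}^{K-1}\alpha_l\big(h(t,K+ls)-h(t,K)\big)=s\,\xi(t)-R(t,s),$$
*where $|R(t,s)|\le R(0,s)\le C(r,K)\,s^K$.*

*Proof.* Let $\varphi(y)=\int_0^y(1-e^{-z})^{K-1}dz$. Expanding the integrand gives
$$\varphi(y)=y-\sum_{l=1}^{K-1}\alpha_l(1-e^{-ly}),\qquad\alpha_l=\frac{(-1)^{l-1}}l\binom{K-1}l.$$
Since $K$ is even, $0\le\varphi(y)\le y^Ke^{(K-1)\max(-y,0)}$. By (2), the stated identity holds with
$$R(t,s)=c_r\int_0^\infty e^{-K\lambda^2/2}\varphi(s\lambda^2/2)\cos(\lambda t)\,\lambda^{-1-r}\,d\lambda.$$
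The first inequality follows from $\varphi\ge0$. The second holds because $e^{-K\lambda^2/2}\varphi(s\lambda^2/2)\le s^K\lambda^{2K}e^{-\lambda^2/2}$ when $s\ge-1$. ∎

*Proof of Theorem 1.1(ii).* Let $K$ be the smallest even integer with $K\ge4/a$, so that
$$n^{-K/4}\le\varepsilon.\tag{7}$$
Let $\sigma$ be the uniform probability measure on the unit sphere, and put
$$\omega=\sum_jw_j\delta_{u_j},\qquad\nu=\omega-\sigma.$$
We have $\int|\langle u,x\rangle|^rd\sigma=\kappa_0[x]^r$, where $\kappa_0\le1$ by Jensen's inequality. Averaging (3) over a sphere shows that $\kappa\le\kappa_0\le(1+3\varepsilon)\kappa$. Consequently
$$\Big|\int|\langle u,x\rangle|^r\,d\nu(u)\Big|\le3\varepsilon[x]^r,\qquad x\in\mathbb R^n.\tag{8}$$

**Step 1.** We linearize (8) in the covariance of an added Gaussian vector.

Call a positive semidefinite matrix $Q$ *admissible* if $\operatorname{tr}Q=n$ and $\|Q\|\le\sqrt n$. For such $Q$, put $s_Q(u)=\langle Qu,u\rangle-1$. Then $s_Q\ge-1$ and $\int s_Q\,d\sigma=0$. Also $\|Q-I\|_{HS}^2\le n^{3/2}$. Since $|G|$ and $G/|G|$ are independent, (F2) and (7) give
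$$\int s_Q^K\,d\sigma=\frac{\mathbb E\langle(Q-I)G,G\rangle^K}{\mathbb E|G|^{2K}}\le Cn^{-K/4}\le C\varepsilon.\tag{9}$$

For $0\le l<K$, add to $x$ in (8) a centered Gaussian vector with covariance $(K-l)I+lQ$, and take expectations. Writing $\mu(x)=1+[x]^2$, we obtain
$$\Big|\int h\big(\langle u,x\rangle,K+ls_Q(u)\big)\,d\nu\Big|\le C\varepsilon\mu(x).$$
Lemma 3.2 and (9) now imply
$$\Big|\int s_Q(u)\,\xi(\langle u,x\rangle)\,d\nu-\int R\big(\langle u,x\rangle,s_Q(u)\big)\,d\omega\Big|\le C\varepsilon\mu(x).\tag{10}$$
Let $M=\sum_jw_j\,u_j\otimes u_j$, which has trace one. At $x=0$, (10) reads
$$\Big|\xi(0)\big(\operatorname{tr}(MQ)-1\big)-\int R(0,s_Q)\,d\omega\Big|\le C\varepsilon.\tag{11}$$

**Step 2.** We show that the remainder in (10) is small for matrices supported on a suitable subspace.

Since $\xi(0)>0$ and $R(0,\cdot)\ge0$, (11) gives $\operatorname{tr}(MQ)\ge1-C\varepsilon$ for every admissible $Q$.

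Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $M$, and let $d=\lfloor n/2\rfloor$. Let $V$ be spanned by orthonormal eigenvectors for $\lambda_1,\dots,\lambda_d$, and let $P$ be the orthogonal projection onto $V$. The matrix $Q_0=(n/d)P$ is admissible. Hence
$$\operatorname{tr}(MP)\ge(1-C\varepsilon)\frac dn\ge\frac14,\qquad\lambda_d\le\frac{1-\operatorname{tr}(MP)}{n-d}\le\frac{1+C\varepsilon}n.\tag{12}$$

Suppose that $Q$ is admissible and $Q=PQP$. Then $\operatorname{tr}(MQ)\le n\lambda_d\le1+C\varepsilon$, so (11) gives $\int R(0,s_Q)\,d\omega\le C\varepsilon$. Using $|R(t,s)|\le R(0,s)$ in (10), we conclude that
$$\Big|\int s_Q(u)\,\xi(\langle u,x\rangle)\,d\nu\Big|\le C\varepsilon\mu(x).\tag{13}$$
This holds for all such $Q$ and all $x$, so $Q$ may be chosen depending on $x$.

**Step 3.** We deduce a Hilbert–Schmidt bound.

For $y\in V$, let $B_y=y\otimes y-|y|^2P/d$. For $x\in V$, define the symmetric operator
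$$J(x)=\int\xi(\langle u,x\rangle)\,B_{Pu}\,d\nu(u)$$
on $V$. If $Q=PQP$ is admissible, then $\operatorname{tr}(B_{Pu}Q)=s_Q(u)-s_{Q_0}(u)$. Thus (13) gives
$$|\operatorname{tr}(J(x)Q)|\le n\Lambda,\qquad\text{where }\Lambda=C\varepsilon\mu(x)/n.$$

Let $k=\lceil\sqrt n\rceil$; we have $2k\le d$ since $n$ is large. Take $Q$ to be $n/k$ times the projection onto the span of any $k$ orthonormal eigenvectors of $J(x)$. It follows that the mean of any $k$ of its eigenvalues $\theta_1\ge\dots\ge\theta_d$ lies in $[-\Lambda,\Lambda]$.

In particular, $|\theta_i|\le\Lambda$ for $k\le i\le d-k+1$. The top $k$ eigenvalues are each at least $-\Lambda$ and have sum at most $k\Lambda$, so their absolute values sum to at most $3k\Lambda$. The same bound holds for the bottom $k$. Therefore
$$\|J(x)\|_{HS}^2\le(d+18k^2)\Lambda^2\le C\varepsilon^2\mu(x)^2/n.$$
For a standard Gaussian vector $G_V$ in $V$, this gives
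$$\mathbb E\|J(G_V)\|_{HS}^2\le C\varepsilon^2/n.\tag{14}$$

**Step 4.** We show that (14) forces $\omega$ to have many atoms.

Define
$$e(v)=\frac{c_r}2\int_0^\infty e^{-(K+v^2)\lambda^2/2}\lambda^{K+1-r}\,d\lambda,\qquad\Theta(u)=e(|Pu|)\,(Pu)^{\otimes K}\otimes B_{Pu}.$$
Then $c\le e\le C$ on $[0,1]$, and $\mathbb E\nabla^KJ(G_V)=(-1)^{K/2}\int\Theta\,d\nu$. By (F2) and (14),
$$\Big\|\int\Theta\,d\nu\Big\|_{HS}^2\le C\varepsilon^2/n.\tag{15}$$

Writing $y=Pu$ and $y'=Pu'$, we have
$$\langle\Theta(u),\Theta(u')\rangle=e(|y|)\,e(|y'|)\,\langle y,y'\rangle^K\Big(\langle y,y'\rangle^2-\frac{|y|^2|y'|^2}d\Big).\tag{16}$$
This is at most $C\langle Pu,u'\rangle^{K+2}$. Integrating twice against $\sigma$ gives
$$\Big\|\int\Theta\,d\sigma\Big\|_{HS}^2\le Cn^{-K/2-1}.\tag{17}$$

The expression (16) can be negative only if $\langle y,y'\rangle^2<1/d$. It is therefore always at least $-Cn^{-K/2-1}$. When $u=u'$, it is at least $c|y|^{2K+4}$. Hence
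$$\Big\|\int\Theta\,d\omega\Big\|_{HS}^2\ge c\sum_jw_j^2|Pu_j|^{2K+4}-Cn^{-K/2-1}.$$
By the Cauchy–Schwarz inequality, Jensen's inequality and (12),
$$\sum_jw_j^2|Pu_j|^{2K+4}\ge\frac1m\Big(\sum_jw_j|Pu_j|^{K+2}\Big)^2\ge\frac{\operatorname{tr}(MP)^{K+2}}m\ge\frac cm.$$

Finally, $\omega=\nu+\sigma$, and $n^{-K/2-1}\le\varepsilon^2/n$ by (7). Combining the last two displays with (15) and (17), we get $c/m\le C\varepsilon^2/n$, as required. ∎

For the upper bound we need a covering estimate for the set $\mathcal B=\{x:[x]\le1\}$.

**Lemma 3.3.** *Let $q\ge1$, let $u_1,\dots,u_m$ be unit vectors, and put*
$$\|x\|_*=\Big(\frac1m\sum_j|\langle u_j,x\rangle|^q\Big)^{1/q}.$$
*Let $\mathcal N_*(t)$ be the smallest number of $\|\cdot\|_*$-balls of radius $t$ covering $\mathcal B$. Then, with $C=C(p,q)$,*
$$\log\mathcal N_*(t)\le\begin{cases}Cn\,t^{-p}(1+\log t),&t\ge1,\\ Cn\log(3/t),&0<t<1.\end{cases}$$

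*Proof.* Let $t\ge1$ and $x\in\mathcal B$. Rounding each coordinate toward zero, write $x=tz+y$, where $z\in\mathbb Z^n$, $|tz_i|\le|x_i|$ and $|y_i|\le\min(t,|x_i|)$. Then
$$\sum_i|z_i|^p\le nt^{-p},\qquad|y|^2\le nt^{2-p}.$$
With $\lambda=1+p\log t$, the number of possible $z$ is at most
$$e^{\lambda nt^{-p}}\Big(\sum_{l\in\mathbb Z}e^{-\lambda|l|^p}\Big)^n\le e^{\lambda nt^{-p}}(1+Ct^{-p})^n.$$
Since $\mathbb E\|G\|_*\le\gamma_q^{1/q}$, (F5) shows that the possible $y$ are covered by $\exp(Cnt^{-p})$ balls of radius $t$. This proves the first bound.

For $t<1$, a seminorm ball of radius $1$ in $\mathbb R^n$ is covered by $(3/t)^n$ balls of radius $t$, by the usual volume argument. The second bound follows from this and the first bound at $t=1$. ∎

*Proof of Theorem 1.1(iii).* Let $S$ be as in (F3). Let $U$ have the law of $S/|S|$ under the probability measure with density $|S|^r/\mathbb E|S|^r$. Then, for some $\kappa_1>0$,
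$$\kappa_1\,\mathbb E|\langle U,x\rangle|^r=[x]^r,\qquad x\in\mathbb R^n.$$
Averaging over $x=G$ gives $\kappa_1\gamma_r=\mathbb E[G]^r$. By Jensen's inequality, $\gamma_r\le\mathbb E[G]^r\le\gamma_p^{r/p}$, so $1\le\kappa_1\le C$.

Let $U_1,\dots,U_m$ be independent copies of $U$. Put $f_x(u)=|\langle u,x\rangle|^r$ and
$$\Delta=\sup_{x\in\mathcal B}\Big|\frac1m\sum_jf_x(U_j)-\frac{[x]^r}{\kappa_1}\Big|.$$
Then $\frac1m\sum_jf_x(U_j)\le1+\Delta$ for all $x\in\mathcal B$.

Fix $\theta$ with $r/2<\theta<\min(r,p/2)$. Since $1-y^r\le2(1-y)^\theta$ on $[0,1]$, we have
$$\big||s|^r-|t|^r\big|\le2|s-t|^\theta\max(|s|,|t|)^{r-\theta},\qquad s,t\in\mathbb R.$$
Let $\|\cdot\|_*$ be the seminorm in Lemma 3.3 for the vectors $U_j$ and the exponent $q=\max\{1,\,2\theta r/(2\theta-r)\}$. By Hölder's inequality, the pseudometric in (F4) satisfies
$$\rho(x,y)\le2(2+2\Delta)^{1-\theta/r}\|x-y\|_*^\theta\le4(1+\Delta)\|x-y\|_*^\theta,\qquad x,y\in\mathcal B.$$
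Since $0<\theta<p/2$, Lemma 3.3 gives $\int_0^\infty\sqrt{\log\mathcal N_*(t)}\,t^{\theta-1}dt\le C\sqrt n$. Therefore (F4) yields
$$\mathbb E\Delta\le C\sqrt{n/m}\,(1+\mathbb E\Delta).$$

The variable $\Delta$ is bounded. So if $m=\lceil C'n/\varepsilon^2\rceil$ with $C'$ sufficiently large, some realization has $\kappa_1\Delta\le\zeta:=r\varepsilon/8$. The matrix with rows $U_j$ then has distortion at most
$$\Big(\frac{1+\zeta}{1-\zeta}\Big)^{1/r}\le e^{3\varepsilon/8}\le1+\varepsilon,$$
and a scalar multiple of it satisfies (1). ∎

## 4. Examples

We give three applications of Theorem 1.1.

**Example 4.1 (Zonotopes).** The zonotope $Z=\sum_{j=1}^m[-a_j,a_j]$ has support function $\sum_j|\langle a_j,x\rangle|$. Let $2\le q<\infty$ and $1/p+1/q=1$, and let $B_q^n$ be the unit ball of $\ell_q^n$. The inclusions
$$B_q^n\subseteq Z\subseteq(1+\varepsilon)B_q^n$$
are equivalent to (1) with $r=1$. For $n\ge\varepsilon^{-3}$, the smallest possible number of segments thus has order $n/\varepsilon^2$. For the Euclidean ball, this remains true whenever $1/\varepsilon$ is at most a fixed power of $n$.

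In the plane, a regular $2m$-gon is a sum of $m$ segments, and the ratio of its circumradius to its inradius is $1/\cos(\pi/2m)$. Hence $N_{2,1}(2,\varepsilon)=O(\varepsilon^{-1/2})$, and the lower bound cannot hold for all $n$ and $\varepsilon$.

**Example 4.2 (Large subspaces of $\ell_r^m$).** Let $k(m,\varepsilon)$ be the largest $n$ such that $\ell_p^n$ embeds into $\ell_r^m$ with distortion $1+\varepsilon$. Then
$$k(m,\varepsilon)\asymp\varepsilon^2m\qquad\text{whenever }m\ge\varepsilon^{-5}.$$
The lower bound follows from Theorem 1.1(iii). For the upper bound, either $k(m,\varepsilon)<\varepsilon^{-3}\le\varepsilon^2m$, or one of (i) and (ii) applies. In particular, the random almost Euclidean subspaces of $\ell_1^m$ given by [G] have the largest possible dimension, up to a constant factor.

**Example 4.3 (Finitely supported spectral measures).** A stable distribution can be approximated by replacing its spectral measure with a finitely supported one; see [BNR]. Let $X$ be the symmetric $r$-stable vector in $\mathbb R^n$ with characteristic function $\exp(-\|x\|_p^r)$. For $p=2$, this is the rotationally invariant law.

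**Proposition 4.4.** *Let $\varepsilon$ be sufficiently small, depending on $p$ and $r$, and let $n\ge\varepsilon^{-3}$. Consider symmetric $r$-stable vectors $X'$ with finitely supported spectral measure such that*
$$|\mathbb P(X\in H)-\mathbb P(X'\in H)|\le\varepsilon\qquad\text{for every half-space }H.$$
*The smallest possible number of atoms has order $n/\varepsilon^2$.*

*Proof.* A symmetric spectral measure with at most $2m$ atoms corresponds to a characteristic function $\exp(-\|Ax\|_r^r)$, where $A$ is an $m\times n$ matrix. Let $Y$ be a standard symmetric $r$-stable variable. Then $\langle X,x\rangle$ and $\langle X',x\rangle$ are distributed as $\|x\|_pY$ and $\|Ax\|_rY$.

The density $f$ of $Y$ is continuous, positive, and decreasing on $(0,\infty)$. In particular, $|t|f(t)\le\frac12$. It follows that
$$c\min(1,|\log\lambda|)\le\sup_t\big|\mathbb P(Y\le t)-\mathbb P(\lambda Y\le t)\big|\le\tfrac12|\log\lambda|.$$
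Thus (1) implies the required approximation. Conversely, the approximation implies that a multiple of $A$ satisfies (1) with $C\varepsilon$ in place of $\varepsilon$, where $C\ge1$. Theorem 1.1 gives both bounds. ∎

## References

[A] N. Alon, On the edge-expansion of graphs, *Combin. Probab. Comput.* 6 (1997).

[ACK] A. Andoni, J. Chen, R. Krauthgamer, B. Qin, D. P. Woodruff and Q. Zhang, On sketching quadratic forms, *Proc. ITCS* (2016).

[BLM] J. Bourgain, J. Lindenstrauss and V. Milman, Approximation of zonoids by zonotopes, *Acta Math.* 162 (1989).

[BNR] T. Byczkowski, J. P. Nolan and B. Rajput, Approximation of multidimensional stable densities, *J. Multivariate Anal.* 46 (1993).

[CKL] C. Carlson, A. Kolla, R. Li, N. Mani, B. Sudakov and L. Trevisan, Lower bounds for Max-Cut in $H$-free graphs via semidefinite programming, *SIAM J. Discrete Math.* 35 (2021).

[FLM] T. Figiel, J. Lindenstrauss and V. Milman, The dimension of almost spherical sections of convex bodies, *Acta Math.* 139 (1977).

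[G] Y. Gordon, Some inequalities for Gaussian processes and applications, *Israel J. Math.* 50 (1985).

[JS1] W. B. Johnson and G. Schechtman, Embedding $\ell_p^m$ into $\ell_1^n$, *Acta Math.* 149 (1982).

[JS2] W. B. Johnson and G. Schechtman, Finite dimensional subspaces of $L_p$, in *Handbook of the Geometry of Banach Spaces*, Vol. I, North-Holland, 2001.

[LT] M. Ledoux and M. Talagrand, *Probability in Banach Spaces*, Springer, 1991.

[LWW] Y. Li, R. Wang and D. P. Woodruff, Tight bounds for the subspace sketch problem with applications, *SIAM J. Comput.* 50 (2021).

[M] J. Matoušek, Improved upper bounds for approximation by zonotopes, *Acta Math.* 177 (1996).

[P] G. Pisier, On the dimension of the $\ell_p^n$-subspaces of Banach spaces, for $1\le p<2$, *Trans. Amer. Math. Soc.* 276 (1983).

[PT] A. Pajor and N. Tomczak-Jaegermann, Subspaces of small codimension of finite-dimensional Banach spaces, *Proc. Amer. Math. Soc.* 97 (1986).

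[S] E. Subag, Following the ground states of full-RSB spherical spin glasses, *Comm. Pure Appl. Math.* 74 (2021).

[ST] G. Samorodnitsky and M. S. Taqqu, *Stable Non-Gaussian Random Processes*, Chapman & Hall, 1994.

[T1] M. Talagrand, Embedding subspaces of $L_1$ into $\ell_1^N$, *Proc. Amer. Math. Soc.* 108 (1990).

[T2] M. Talagrand, Embedding subspaces of $L_p$ in $\ell_p^N$, in *Geometric Aspects of Functional Analysis*, Oper. Theory Adv. Appl. 77, Birkhäuser, 1995.

[W] L. R. Welch, Lower bounds on the maximum cross correlation of signals, *IEEE Trans. Inform. Theory* 20 (1974).
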